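\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\FF{\mathbb F}\def\WW{\mathbb W}\def\AAA{\mathbb A}\def\Gm{\mathbb G_m}
\def\Ac{\mathcal A}\def\Dc{\mathcal D}\def\Ec{\mathcal E}\def\Hc{\mathcal H}
\def\Mc{\mathcal M}\def\Oc{\mathcal O}\def\Pc{\mathcal P}\def\Tc{\mathcal T}
\def\As{\mathscr A}\def\Bs{\mathscr B}\def\Xf{\mathfrak X}\def\Yf{\mathfrak Y}
\def\gen{\mathfrak g}\def\men{\mathfrak m}\def\sel{\mathfrak{sl}}
\def\on{\operatorname}\def\wt{\widetilde}\def\wh{\widehat}\def\ol{\overline}
\def\Hom{\on{Hom}}\def\End{\on{End}}\def\Ext{\on{Ext}}\def\Perf{\on{Perf}}
\def\Spec{\on{Spec}}\def\ad{\on{ad}}\def\reg{\mathrm{reg}}
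\def\sHom{\mathcal Hom}\def\sEnd{\mathcal End}\def\Car{\mathsf C}
\def\pf{\noindent{\sl Proof: }}

\title{Perverse schobers and symplectic singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bondal, Kapranov and Schechtman attached to the Grothendieck resolution of $\sel_3$ a diagram of categories, and verified for it all the axioms of a perverse schober but one. We construct a perverse schober, satisfying all the axioms, for the web of flops of an arbitrary conical symplectic singularity. It is defined on the whole K\"ahler torus. If a symplectic resolution exists, the generic stalk is the coherent derived category of a minimal model. In general it is the perfect derived category of a Cohen--Macaulay order on a minimal model, Morita trivial on the smooth locus.

For $\sel_3$, the germ of our schober at the identity is a subdiagram of the original one. The remaining axiom holds on this subdiagram and fails on the full diagram.
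\end{abstract}

\addtocounter{section}{-1}
\tableofcontents

\section{Introduction}

\paragraph{A. The problem.}
It was proposed in \cite[\S3C]{BKS} that the local systems of categories arising from webs of flops extend to perverse schobers. The main theorem of that paper \cite[\S8]{BKS} concerns the Grothendieck resolution of $\sel_3$. It has a smooth variety $Y_C$ for each cell $C$ of the coroot arrangement. The diagram of the $D^b(Y_C)$, called the {\em $\sel_3$-flober}, is shown to satisfy the axioms of a schober with one possible exception: invertibility of the {\em Schubert transform} $D^b(Y_C)\to D^b(Y_{-C})$ for a ray $C$. The introduction of \cite{BKS} also predicts a schober on a torus, and points to symplectic resolutions as a wider context.

Our goal is to construct the schober on the torus for every conical symplectic singularity, whether or not it has a symplectic resolution.

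\paragraph{B. Summary of the results.}
Let $V$ be a conical symplectic singularity. That is, $V$ is a normal affine variety over $\CC$ with rational singularities, $\CC[V]$ is positively graded, and $V^\reg$ has a symplectic form of some degree $q>0$. Let $Z$ be the affinization of the universal Poisson deformation of a $\QQ$-factorial terminalization of $V$. By Namikawa \cite{N1}, the projective $\QQ$-factorial terminalizations
\[
X_\theta\longrightarrow Z
\]
are labelled by the chambers $\theta$ of a hyperplane arrangement $\Hc$ in $\on{Cl}(Z)\otimes\RR$. They form the {\em web of flops} of $V$.

Fix a lattice $P\subset\on{Cl}(Z)$ of finite index whose elements are Cartier on all the $X_\theta$. The base of the deformation is $P_\CC$. Let $\Delta\subset P^*$ consist of one primitive equation for each hyperplane of $\Hc$. We write $\Hc_N$ for the arrangement of the affine hyperplanes $\alpha=m/N$ in $P_\RR$, where $\alpha\in\Delta$ and $m\in\ZZ$. Its open cells are called {\em alcoves}. For a reflexive sheaf $M$ on $Z$ and $\chi\in P$, we write $M(\chi)$ for the reflexive twist.

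\begin{thm}\label{main}
There are an integer $N\geq1$ and reflexive sheaves $M_A$ on $Z$, labelled by the alcoves of $\Hc_N$ and satisfying $M_{A+\chi}=M_A(\chi)$, with the following properties.

(a) The categories
\[
\Ec_C=\Perf\Bigl(\End_Z\Bigl(\bigoplus\nolimits_{A\geq C}M_A\Bigr)\Bigr)
\]
form an $\Hc_N$-schober: idempotency, collinear transitivity and invertibility hold for cells of all dimensions. It is $P$-equivariant, so it is a schober on the torus $P_\CC/P$.

(b) Each $X_\theta$ carries a maximal Cohen--Macaulay algebra $\Bs_\theta=\sEnd(E)$, with $E$ reflexive and locally free on $X_\theta^\reg$. For every alcove $A$ there is an equivalence
\[
\rho_\theta:\Ec_A\longrightarrow\Perf(X_\theta,\Bs_\theta).
\]
These equivalences take translation by $\chi$ to $-\otimes\Oc(\chi)$. They commute with the flopping functor $\varphi_{AB}$ whenever the set $A-B$ meets $\theta$. If $V$ has a projective symplectic resolution, then $\Perf(X_\theta,\Bs_\theta)\simeq D^b(X_\theta)$.

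(c) The schober and the equivalences persist after base change to any commutative $\CC[P_\CC]$-algebra. In particular, every conical symplectic resolution $X$ carries a schober on $P_\CC/P$ with generic stalk $D^b(X)$.
\end{thm}

The next statement shows how the theorem of \cite{BKS} fits in.

\begin{thm}\label{groth}
Let $V$ be the nilpotent cone of a semisimple Lie algebra $\gen$ and $P$ the weight lattice. Thus the $X_\theta$ are the flopped Grothendieck resolutions.

(a) One can take $N=1$, and choose the $M_A$ so that the germ at $0$ gives an $\Hc$-schober with chamber categories $D^b(X_\theta)$, in which adjacent chambers are related by the flop functors of \cite{BKS}.

(b) For $\gen=\sel_3$ this germ is the subdiagram of the $\sel_3$-flober thickly generated by the chamber categories. In particular, the Schubert transform is invertible on this subdiagram. It is not an equivalence $D^b(Y_C)\to D^b(Y_{-C})$.
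\end{thm}

\paragraph{C. Relation to earlier work.}
For symplectic resolutions, a local system on the open stratum of the torus was conjectured by Bezrukavnikov and Okounkov, see \cite{HLS,We}. The idea of producing it by quantization in characteristic $p$ is theirs. For the Springer and Grothendieck resolutions the local system is due to Bezrukavnikov, Mirkovi\'c and Riche \cite{BR,BM}; see \cite{Bo,HLS} for other cases. Schobers were constructed by \v Spenko and Van den Bergh \cite{SV} for quasi-symmetric representations and by Webster \cite{We} for Coulomb branches; see also \cite{GMW} for the hypertoric case. Our formula for $\Ec_C$ is modelled on \cite{SV,We}.

Tilting bundles were obtained from quantization by Bezrukavnikov and Kaledin \cite{BK2,Ka2}. Losev \cite{L2} applied this method to singular terminalizations of quotient singularities. We need a quantization in characteristic $0$ whose reductions have a large centre and split; in \cite[\S2.7]{L3} this is discussed for particular families of examples. We obtain it in general by working on the Cox space of $Z$. For the nilpotent cone this is the affine closure of $T^*(G/U)$, whose singularities were determined by Gannon \cite{Ga}. Our treatment of the Brauer group uses an idea of Kubrak and Travkin \cite{KT}.

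\paragraph{D. Organization and scope.}
In \S1 we give a formal criterion for a diagram to be a schober. In \S2 we reduce Theorem \ref{main} to the existence of a tilting family, and quantize the Cox space. The quantization is reduced modulo $p$ in \S3, and the family is constructed in \S4. Theorem \ref{groth} is proved in \S5.

We do not prove that the schober is independent of the auxiliary prime $p$. When $X_\theta$ is singular, we do not claim that $\Bs_\theta$ has finite global dimension.

\section{A criterion for schobers}

\paragraph{A. Reminder on schobers.}
We use the definition of \cite[\S3D]{BKS}, which categorifies \cite{KS}; see \cite{SV} for affine arrangements. A schober consists of triangulated categories $\Ec_C$ and a 2-functorial system of exact functors $\gamma_{CC'}:\Ec_C\to\Ec_{C'}$, $C\leq C'$, with adjoints $\delta_{C'C}$. As for pullback and pushforward in a flober, $\delta$ is the left adjoint. The axioms are:
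\begin{enumerate}
\item[(1)] The units $\on{Id}\to\gamma_{CC'}\delta_{C'C}$ are isomorphisms. One then puts $\varphi_{CC'}=\gamma_{DC'}\delta_{CD}$ for any $D\leq C,C'$.
\item[(2)] If $C_1,C_2,C_3$ have a common face and a line segment meets them in this order, then $\varphi_{C_2C_3}\varphi_{C_1C_2}\to\varphi_{C_1C_3}$ is an isomorphism.
\item[(3)] If $C,C'$ have the same affine span and a common wall, then $\varphi_{CC'}$ is an equivalence.
\end{enumerate}

\paragraph{B. Statement of the criterion.}
Consider an idempotent complete additive category generated, under sums and summands, by objects $M_A$ labelled by the alcoves of $\Hc_N$. Let $\Tc$ be its bounded homotopy category. Let $\Ec_C\subset\Tc$ be the thick subcategory generated by the $M_A$ with $A\geq C$. Thus $\Ec_C\simeq\Perf(\End(\bigoplus_{A\geq C}M_A))$. Suppose that for each chamber $\theta$ of $\Hc$ we have an exact functor $\rho_\theta:\Tc\to\Dc_\theta$ such that:
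\begin{itemize}
\item[(R1)] $\rho_\theta$ restricts to an equivalence $\Ec_A\to\Dc_\theta$ for each alcove $A$.
\item[(R2)] If $A-B$ meets $\theta$, then $\rho_\theta$ is bijective on $\Hom(y,x)$ for all $y\in\Ec_B$, $x\in\Ec_A$.
\end{itemize}

\begin{thm}\label{formal}
Each inclusion $\Ec_C\subset\Tc$ has a right adjoint $\pi_C$. The inclusions and their adjoints form a schober, with $\varphi_{CC'}=\pi_{C'}|_{\Ec_C}$. If $A-B$ meets $\theta$, then $\rho_\theta\varphi_{AB}\simeq\rho_\theta$ on $\Ec_A$.
\end{thm}

\paragraph{C. Alcoves.}
Write $A\succeq_\theta B$ if, for every hyperplane separating $A$ from $B$, the alcove $A$ lies on the side into which $\theta$ points. Say that $B$ is {\em between} $A$ and $A'$ if no hyperplane separates $B$ from both of them. In that case, for any $\theta$ meeting $A-A'$,
\begin{equation}\label{between}
A\succeq_\theta B,\qquad B\succeq_\theta A',\qquad A\succeq_\theta A'.
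\end{equation}

\begin{lem}\label{alc}
(a) For any alcoves $A,B$, the adjoint $\pi_B$ is defined on $\Ec_A$ and gives an equivalence $\Ec_A\to\Ec_B$.

(b) If $A\succeq_\theta B$, then $\rho_\theta$ inverts the counit $\pi_Bx\to x$ for $x\in\Ec_A$, and the conclusion of (R2) holds.

(c) If $B$ is between $A$ and $A'$, then $\Hom(z,\pi_Bx)\to\Hom(z,x)$ is bijective for $x\in\Ec_A$, $z\in\Ec_{A'}$.
\end{lem}

\pf Suppose first that $A-B$ meets $\theta$. By (R1) and (R2), there is a morphism $x'\to x$ with $x'\in\Ec_B$ which is inverted by $\rho_\theta$. By (R2), any such morphism is a counit. This proves (a), and also (b) in this special case.

Now let $A\succeq_\theta B$. A generic segment from $A$ to $B$ passes through successively adjacent alcoves $A=A_0,\dots,A_m=B$. There is one chamber $\theta'$ meeting all the $A_i-A_j$, $i\leq j$. Put $x_0=x$ and $x_{i+1}=\pi_{A_{i+1}}x_i$. The composite $x_m\to x$ is inverted by $\rho_{\theta'}$, so it is the counit of $\pi_B$. Each $A_i-A_{i+1}$ also meets $\theta$, as one sees near the common wall. So $\rho_\theta$ inverts each $x_{i+1}\to x_i$, and hence the counit. For $y\in\Ec_B$ we get
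\[
\Hom(y,x)=\Hom(y,\pi_Bx)=\Hom(\rho_\theta y,\rho_\theta x).
\]
This proves (b). Part (c) follows from (b) and \eqref{between}. \qed

\paragraph{D. Proof of Theorem \ref{formal}.}
For a cell $C$ and an alcove $A$, let $C\circ A\geq C$ be the alcove lying on the same side as $A$ of every hyperplane containing $C$. It is between $A$ and any alcove $A'\geq C$. By Lemma \ref{alc}(c), the adjoint $\pi_C$ exists on $\Ec_A$, and
\[
\pi_Cx=\pi_{C\circ A}\,x,\qquad x\in\Ec_A.
\]
The objects on which $\pi_C$ is defined form a thick subcategory, so $\pi_C$ exists on $\Tc$. Axiom (1) holds because the $\delta$'s are inclusions.

Let $C_1,C_2,C_3$ be collinear, and let $A_1\geq C_1$, $A_3\geq C_3$ be alcoves. Suppose that the equation of a hyperplane is positive on $A_1$ and $A_3$. Then it is nonnegative on $C_1$ and $C_3$, hence on $C_2$, and so it is positive on $C_2\circ A_1$. Thus $C_2\circ A_1$ is between $A_1$ and $A_3$. By Lemma \ref{alc}(c), $\Hom(z,\pi_{C_2}x)=\Hom(z,x)$ for $x\in\Ec_{A_1}$, $z\in\Ec_{A_3}$. Such objects generate $\Ec_{C_1}$ and $\Ec_{C_3}$, which proves (2).

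Let $C,C'$ have the same affine span. Take alcoves $A,B\geq C$ and objects $x\in\Ec_A$, $y\in\Ec_B$. Put $A'=C'\circ A$. The map
\[
\Hom(x,y)\longrightarrow\Hom(\pi_{C'}x,\pi_{C'}y)=\Hom(\pi_{A'}x,y)
\]
is composition with the counit $\pi_{A'}x\to x$. The hyperplanes separating $A$ from $B$ contain $C$, and those separating $A$ from $A'$ do not. So $A$ is between $B$ and $A'$. By \eqref{between} and Lemma \ref{alc}(b), a single $\rho_\theta$ computes both groups and inverts this counit. Hence $\varphi_{CC'}$ is fully faithful. Its image is thick, and contains $\Ec_{A'}$ for every $A'\geq C'$, because $A'=C'\circ(C\circ A')$. This proves (3). The last assertion is Lemma \ref{alc}(b). \qed

\section{The web of flops and its Cox space}

\paragraph{A. The web of flops.}
Put $r=\on{rk}P$. We may assume $r>0$, since otherwise $M_A=\Oc_Z$ will do. We use the following results of Namikawa; see \cite[Main Theorem, Corollary 7, Remark 10]{N1} and \cite{N2,N3}.
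\begin{itemize}
\item[(N1)] $Z$ and the $X_\theta$ have rational Gorenstein singularities and trivial canonical class. The ring $\CC[Z]$ is positively graded, and linear functions on $P_\CC$ have degree $q$.
\item[(N2)] The morphism $X_\theta\to Z$ is projective, small and $\Gm$-equivariant, with nef cone $\ol\theta$. It is an isomorphism where $\prod_{\alpha\in\Delta}\alpha\neq0$.
\item[(N3)] $X_\theta$ is flat over $P_\CC$ with irreducible fibres, and its singular locus has codimension $\geq4$. It is smooth if $V$ has a projective symplectic resolution.
\item[(N4)] $X_\theta^\reg$ is smooth over $P_\CC$. It has a relative symplectic form $\omega$ of degree $q$, whose class on the fibre over $t$ is $c_1(t)$.
\end{itemize}
The Kawamata--Viehweg theorem gives
\begin{equation}\label{KV}
H^{>0}(X_\theta,\Oc(\chi))=0,\qquad\chi\in P\cap\ol\theta.
\end{equation}
We shall often use the {\em contraction principle}. If a scheme is equivariantly proper over the spectrum of a positively graded ring whose degree $0$ part is local, then every nonempty closed $\Gm$-stable subset meets the fibre over the closed vertex.

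\paragraph{B. Tilting families.}
Given reflexive sheaves $M_A$ on $Z$, we write $E_A=E_A^\theta$ for their reflexive strict transforms on $X_\theta$.

\begin{Defi}
Nonzero reflexive sheaves $M_A$ with $M_{A+\chi}=M_A(\chi)$ form a {\em tilting family} if the following hold on each $X_\theta$.
\begin{itemize}
\item[(T1)] The sheaves $\sHom(E_B,E_A)$ are maximal Cohen--Macaulay, and each $E_A$ is locally a summand of a sum of copies of each $E_B$.
\item[(T2)] Fix an alcove $A_0$ and put $\Bs_\theta=\sEnd(E_{A_0})$. Then each $\sHom(E_{A_0},E_A)$ generates $\Perf(X_\theta,\Bs_\theta)$ as a thick subcategory.
\item[(T3)] $H^{>0}(X_\theta,\sHom(E_B,E_A))=0$ if $A-B$ meets $\theta$.
\end{itemize}
\end{Defi}
By (T1), changing $A_0$ changes $\Bs_\theta$ by a Morita equivalence. So we may regard the $E_A$ as locally projective objects of $\Perf(X_\theta,\Bs_\theta)$.

\begin{thm}\label{family}
A tilting family exists for some $N$.
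\end{thm}

\noindent{\sl Deduction of Theorem \ref{main}: }
Apply Theorem \ref{formal} to the sums of summands of the $M_A$, with $\rho_\theta(M_A)=E_A^\theta$. Condition (R2) is (T3). Condition (R1) follows from (T2) and the case $A=B$ of (T3). Twisting by $P$ acts on $\Tc$ and takes $\Ec_C$ to $\Ec_{C+\chi}$.

On $X_\theta^\reg$ the algebra $\sEnd(E_A)$ is locally free by (T1). A reflexive module over a regular local ring is free if its endomorphism ring is \cite{AG}. So $E_A$ is locally free there. This proves (a) and (b).

By (T1) and (N3), the sheaves $\sHom(E_B,E_A)$ are flat over $P_\CC$. Hence (T3) survives any affine base change, and in that situation $H^0$ commutes with the base change. Generation survives as well. So (R1) and (R2) hold for the additive category with base changed $\Hom$-spaces, which proves (c). \qed

\paragraph{C. The Cox space.}
Let $T=\Spec\CC[P]$ and
\[
R=\bigoplus_{\chi\in P}R_\chi,\qquad R_\chi=\Gamma(Z,\Oc(\chi)),\qquad\Mc=\Spec R.
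\]
The Cox ring of a positively graded klt singularity is finitely generated, with Gorenstein canonical singularities \cite[Theorem 2]{Br}. Our $R$ is the ring of invariants of a finite group in the Cox ring of $Z$, so it has rational singularities.

Let $\Pc_\theta\to X_\theta$ be the $T$-torsor defined by the $\Oc(\chi)$. It is the open set of $\theta$-semistable points of $\Mc$. Its ring of functions is $R$, so its complement has codimension $\geq2$. Put
\[
\Mc^\circ=\bigcup\nolimits_\theta\Pc_\theta^\reg,\qquad\Xf=\Mc^\circ/T.
\]
Thus $\Xf$ is the smooth non-separated scheme glued from the $X_\theta^\reg$.

Lift the $\Gm$-action to $\Mc$. The only homogeneous units of $R$, and the only elements of bidegree $(0,0)$, are constants. So the cone of bidegrees is strictly convex. After rescaling the grading, and with it $q$, and changing the lift, we may therefore assume that $R$ is positively graded. The word {\em degree} will refer to this grading, and {\em weight} to the $P$-grading.

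\begin{prop}\label{cox}
(a) $\Mc$ is a conical symplectic singularity, with a $T$-invariant form of degree $q$. For $\xi\in P^*$, viewed as a function on $\Mc$, and $f\in R_\chi$, we have $\{\xi,f\}=\xi(\chi)f$.

(b) $\Mc\setminus\Mc^\circ$ has codimension $\geq4$, and $H^2(\Mc^\circ,\CC)=0$.
\end{prop}

\pf (a) Let $e_i$ be a basis of $P$ and $t_i$ the dual coordinates. The module $H^2_{dR}(X_\theta^\reg/P_\CC)$ is graded, and bounded below by the codimension bound in (N3). It has a Gauss--Manin connection, so it is free. Hence (N4) gives $[\omega]=\sum t_i\,c_1(\Oc(e_i))$ in this module.

Since $H^1(X_\theta^\reg,\Oc)=0$, the same equality holds in the hypercohomology of $\Omega^{\geq1}_{\rm rel}$. In \v Cech terms it says the following. There is a $T$-invariant relative $1$-form $\beta$ on $\Pc_\theta^\reg$ with $d\beta=\omega$, which is locally $\pm\sum t_i\,d\log z_i$ plus a form on $X_\theta$. Here the $z_i$ are fibre coordinates. By the same vanishing, $\beta$ lifts to an absolute $T$-invariant form, which we may take of degree $q$.

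Its differential restricts to $\omega$ on the fibres over $P_\CC$, and has contraction $\mp dt_i$ with $z_i\partial_{z_i}$. So it is symplectic, and after a choice of sign its bracket is as stated. It extends to a symplectic form on $\Mc^\reg$, since the complement of $\Pc_\theta^\reg$ has codimension $\geq2$.

(b) Let $x$ lie in no $\Pc_\theta$. The weights of the functions not vanishing at $x$ generate a cone that meets no chamber. So $x$ is fixed by a nontrivial cocharacter $\nu$ of $T$.

Let $\Mc^+$ be the set of points having a limit under $\nu(t)$ as $t\to0$. It misses $\Pc_\theta$ if $\nu$ takes a negative value on $\theta$. So it has codimension $\geq2$. The projective morphism $\on{Proj}\bigoplus_{n\geq0}R_{\nu=n}\to\Spec R_{\nu=0}$ is dominant, hence surjective. Therefore every $\nu$-fixed point lies in the closure of a nontrivial orbit in $\Mc^+$, and the fixed locus has codimension $\geq3$.

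Together with (N3), this shows that $\Mc\setminus\Mc^\circ$ has codimension $\geq3$. The components of the singular locus of $\Mc$ have even codimension \cite{Ka1}. So do the fixed loci in $\Mc^\reg$, being symplectic. This gives the bound $4$.

Thus $\Mc$ is terminal, and $\on{Cl}(\Mc)=\on{Cl}(Z)/P$ is finite. For a $\QQ$-factorial terminalization $X$ of a conical symplectic singularity one has $H^2(X^\reg,\CC)=\on{Cl}(X)\otimes\CC$, see \cite{N2} and \cite[\S4.4]{LMM}. We apply this to $X=\Mc$. \qed

\medskip
Since $R$ is Cohen--Macaulay, for a finite $R$-module $G$ that is locally free on $\Mc^\circ$ we have
\begin{equation}\label{ext}
H^i(\Mc^\circ,G^\vee)=\Ext^i_R(G,R),\qquad i\leq2.
\end{equation}
So in this range the cohomology of vector bundles on $\Mc^\circ$ is finitely generated, and $H^1(\Oc)=H^2(\Oc)=0$.

\begin{lem}\label{forms}
(a) For $j\geq1$, all degrees in $H^0(\Mc^\circ,\Omega^j)$ are positive.

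(b) The map $d:H^1(\Mc^\circ,\Omega^1)\to H^1(\Mc^\circ,\Omega^2)$ is injective in degree $0$.
\end{lem}

\pf (a) Forms on the smooth locus of a klt variety extend to any resolution \cite{GKKP}. Take an equivariant projective resolution $\wt\Mc$. Its open Bia\l ynicki-Birula cell is an affine bundle over a smooth projective variety $\Phi\subset\wt\Mc$, with fibre coordinates of positive degree. So a form $\eta$ of degree $\leq0$ is, on this cell, the pullback of $\eta|_\Phi$. In particular it is closed. Its complex conjugate defines a class in $H^j(\wt\Mc^{an},\Oc)=0$. Restricting to $\Phi$ and using Hodge theory, we get $\eta|_\Phi=0$. (This last argument is borrowed from \cite{Ka1}.)

(b) Consider the Hodge--de Rham spectral sequence in degree $0$. There $H^1(\Oc)$ and $H^0(\Omega^3)$ vanish. So the kernel in question is $E_\infty^{1,1}$, which is zero by Proposition \ref{cox}(b). \qed

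\paragraph{D. Quantization.}
A {\em graded quantization} of $R$ is a graded flat $\CC[\hbar]$-algebra $R_\hbar$, with $\deg\hbar=q$ and $R_\hbar/\hbar=R$, in which $\hbar^{-1}[-,-]$ induces the Poisson bracket. For a $\QQ$-factorial terminal conical symplectic singularity, graded quantizations are classified by $H^2$ of the smooth locus; see \cite{BK1} and \cite[\S3]{L1}. Hence $R_\hbar$ exists and is unique.

It has no nontrivial graded automorphism equal to the identity modulo $\hbar$. Indeed, the first nonzero term $\hbar^nD$ of such an automorphism would give a $1$-form of degree $(1-n)q\leq0$.

The opposite algebra, with $\hbar$ replaced by $-\hbar$, is again a graded quantization. So there is a unique graded anti-involution $\sigma$ that is the identity modulo $\hbar$ and has $\sigma(\hbar)=-\hbar$. Each $\xi\in P^*$ has a unique $\sigma$-invariant lift $\wt\xi$ of degree $q$.

The algebraic group of graded $\CC[\hbar]$-automorphisms of $R_\hbar$ embeds into that of $R$. Its Lie algebra contains the $\hbar^{-1}\ad\wt\xi$, so the group contains $T$. Thus $R_\hbar$ is $P$-graded, $\sigma$ preserves weights, the $\wt\xi$ have weight $0$, and
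\begin{equation}\label{moment}
[\wt\xi,a]=\hbar\,\xi(\chi)\,a,\qquad a\in R_{\hbar,\chi}.
\end{equation}
We put $\Ac=R_\hbar/(\hbar-1)=\bigoplus_\chi\Ac_\chi$. The $\wt\xi$ generate a central subalgebra $\CC[P_\CC]\subset\Ac_0$.

\section{Reduction to positive characteristic}

\paragraph{A. Models.}
Choose flat models of all the above data over a finitely generated subring $S\subset\CC$, smooth over $\ZZ$. We enlarge $S$ finitely many times without further comment. Let $k$ be an algebraically closed extension of the residue field of a closed point of $\Spec S$, of characteristic $p\nmid2q$. In this section everything is over $k$, with unchanged notation.

We may assume that $R$ is normal and Cohen--Macaulay, and that the assertions of \S2 on smoothness, codimension and the isomorphism locus of $X_\theta\to Z$ remain true. We may also assume the following three facts.
\begin{itemize}
\item $R$ is Frobenius split, being a general reduction of a rational Gorenstein singularity \cite{Ha}. Taking the weight $0$ component of a splitting, we see that $\Xf$ is Frobenius split too.
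\item Lemma \ref{forms} holds. Indeed, by \eqref{ext} and generic freeness, the groups involved commute with base change.
\item \eqref{KV} holds. Indeed, the monoid $P\cap\ol\theta$ has finitely many generators $\chi_j$, and they are semiample. So over $S$ the module $\bigoplus_{m_j\geq0}H^i(X_\theta,\Oc(\sum m_j\chi_j))$ is finite over a finitely generated $S$-algebra. For $i>0$ it vanishes after localizing $S$.
\end{itemize}

Let $Z^1$ and $B^1$ be the sheaves of closed and of exact $1$-forms. The Cartier operator $\Car:Z^1\to\Omega^1$ is surjective with kernel $B^1$, and divides degrees by $p$. On both $\Mc^\circ$ and $\Xf$, the sheaf $B^1$ is a summand of the Frobenius pushforward of $\Oc$. So $H^1(B^1)=H^2(B^1)=0$, and $\Car$ is surjective on $H^0$ and bijective on $H^1$. Let
\[
\tau:H^1(\Omega^1)\xrightarrow{\ \Car^{-1}\ }H^1(Z^1)\longrightarrow H^1(\Omega^1).
\]
This operator is $p$-linear and multiplies degrees by $p$.

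\begin{lem}\label{H1}
All degrees in $H^1(\Mc^\circ,\Omega^1)$ and in $H^0(\Xf,\Omega^1)$ are positive. Chern classes identify $P\otimes k$ with the part of $H^1(\Xf,\Omega^1)$ of degree $\leq0$.
\end{lem}

\pf On $\Mc^\circ$, the kernel of $H^1(Z^1)\to H^1(\Omega^1)$ is a subquotient of $H^0(\Omega^2)$. So $\tau$ is injective in degrees $\leq0$. As the degrees are bounded below, none is negative. In degree $0$ the operator $\tau$ is bijective, while $d\tau=0$ and $d$ is injective. So the degree $0$ part vanishes too.

The $T$-invariant $1$-forms on $\Mc^\circ$ form a sheaf on $\Xf$ that is an extension of $P\otimes\Oc$ by $\Omega^1_\Xf$. The connecting map is $c_1$. The long exact sequence gives the remaining claims. \qed

\paragraph{B. The Frobenius centre.}
We now show that our quantization is Frobenius-constant, in the terminology of \cite{BK2}.

\begin{prop}\label{centre}
There is a unique ring homomorphism $s$ from $R$ to the centre of $R_\hbar$ that multiplies degrees and weights by $p$ and satisfies $s(f)\equiv f^p\bmod\hbar$. It satisfies $\sigma s=s$, and
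\[
s(\xi)=\wt\xi^{\,p}-\hbar^{p-1}\wt\xi,\qquad\xi\in P^*.
\]
\end{prop}

\pf Ore localization gives sheaves $\Oc_\hbar/\hbar^n$ on $\Mc^\circ$. We work on affine charts stable under $T\times\Gm$. Write $H_f=\{f,-\}$; then $H_f=0$ exactly when $f$ is a $p$th power.

We show by induction that Frobenius has a unique homogeneous lift to a ring map $s_n:\Oc\to\Oc_\hbar/\hbar^n$ such that $\ad z_f\equiv0\bmod\hbar^{n+1}$ for every lift $z_f$ of $s_n(f)$. The case $n=1$ is clear. Given $s_n$, put $m=q-nq/p$. Either $m$ is not an integer, or $n\geq p$ and $m\leq0$.

\smallskip\noindent{\sl (I) The local obstruction.}
The derivation $D_f=\hbar^{-n-1}\ad z_f$ reduces modulo $\hbar$ to a Poisson derivation. This has the form $g\mapsto\beta_f(H_g)$ for a closed $1$-form $\beta_f$. Changing the lift $z_f$ changes $\beta_f$ by an arbitrary exact form. The map $f\mapsto\Car\beta_f$ is a derivation. Hence
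\[
o(H_f,H_g)=(\Car\beta_f)(H_g)
\]
defines a global bilinear form $o$ on the tangent bundle, of degree $m$. We claim that $o=0$. By Lemma \ref{forms}(a), it suffices to show that $o$ is skew when $n\geq p$.

Take $f$, a lift $\wt f$, and $z_f$ homogeneous. Then $z_f\equiv\wt f^{\,p}\bmod\hbar^{p-1}$. Indeed, the adjoint actions of both elements vanish modulo $\hbar^p$. So a first discrepancy $\hbar^jc$ with $0<j<p-1$ would have $H_c=0$. But the degree of $c$ is prime to $p$, so $c$ is not a $p$th power.

Write $z_f=\wt f^{\,p}-\hbar^{p-1}c$. Since $\ad z_f\equiv0\bmod\hbar^{p+1}$, we have $H_c=H_f^p$. Any derivation $D$ satisfies $D(\wt f^{\,p})=(\ad\wt f)^{p-1}D\wt f$. Therefore, modulo $\hbar^p$,
\[
D_gz_f\equiv\hbar^{p-1}\bigl(H_f^{p-1}\beta_g(H_f)-\beta_g(H_f^p)\bigr)=-\hbar^{p-1}\,o(H_g,H_f)^p.
\]
The last equality is Cartier's formula for $\Car$. Since $D_gz_f=-D_fz_g$, the form $o$ is skew.

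\smallskip\noindent{\sl (II) Gluing.}
Consider the pairs $(f,z)$, where $z\in\Oc_\hbar/\hbar^{n+1}$ lifts $s_n(f)$ and $\ad z\equiv0\bmod\hbar^{n+2}$. By (I), they form a commutative square zero extension of $\Oc$ by $\hbar^n\Oc^p$. It has homogeneous splittings on the charts, since these are smooth and tori are linearly reductive.

Two such splittings differ by $f\mapsto\hbar^nv(f)^p$, where $v$ is a vector field corresponding to a $1$-form of degree $m$. Both $H^0(\Omega^1)$ and $H^1(\Omega^1)$ vanish in this degree. So $s_{n+1}$ exists and is unique.

The global sections of $\Oc_\hbar/\hbar^n$ are $R_\hbar/\hbar^n$, and the grading is positive. So the $s_n$ define $s$. Uniqueness gives $\sigma s=s$.

\smallskip\noindent{\sl (III) The formula.}
By \eqref{moment}, the element $\wt\xi^{\,p}-\hbar^{p-1}\wt\xi-s(\xi)$ is central. It has degree $pq$ and is divisible by $\hbar$. If it is nonzero, its leading coefficient is a $p$th power. For degree reasons it is then a scalar multiple of $\hbar^p$. It is also $\sigma$-invariant, and $p$ is odd. So it is zero. \qed

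\paragraph{C. Quantized line bundles.}
Through $s$, the algebra $R_\hbar$ is a finite $R[\hbar]$-module and $\Ac$ is a finite $R$-module. The $P$-graded module $\bigoplus_\eta R_{\hbar,\chi+p\eta}$ defines a sheaf $\As_{\hbar,\chi}$ on each $X_\theta\times\AAA^1$, and on $\Xf\times\AAA^1$. At $\hbar=0$ it is the Frobenius pushforward of $\Oc(\chi)$. Let $\As_\chi$ be its restriction to $\hbar=1$. Note that $\As_{\chi+p\eta}=\As_\chi\otimes\Oc(\eta)$.

Let $\Yf=\Xf\times_{P_k}(P_k\times\AAA^1)$, formed with the map $\xi\mapsto\wt\xi^{\,p}-\hbar^{p-1}\wt\xi$.

\begin{prop}\label{sheaves}
(a) $\Ac$ is maximal Cohen--Macaulay over $R$, and Azumaya over $\Mc^\circ$.

(b) On $X_\theta$ we have $\As_\chi\otimes_{\As_0}\As_\eta\simeq\As_{\chi+\eta}$. For $\chi\in\ol\theta$ we have $H^{>0}(X_\theta,\As_\chi)=0$.

(c) The ideal $\Ac_{-\chi}\Ac_\chi\subset\Ac_0$ contains a power of $\prod_{\alpha\in\Delta}(\wt\alpha^p-\wt\alpha)$.

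(d) With the $\wt\xi$ acting on the right, $\As_{\hbar,\chi}$ is a vector bundle of rank $p^{\dim V}$ on $\Yf$.
\end{prop}

\pf (a) The graded module $R_\hbar$ is maximal Cohen--Macaulay because $R_\hbar/\hbar$ is. Hence so is $\Ac$, and $R_\hbar$ is locally free on $\Mc^\circ\times\AAA^1$. There the non-Azumaya locus is the zero set of a determinant.

Suppose it has a component not contained in $\{\hbar=0\}$. The closure of this component in $\Mc\times\AAA^1$ is conical, of codimension $\leq1$. So it meets $\Mc\times\{0\}$ in codimension $\leq1$, and hence meets $\Mc^\circ\times\{0\}$. Take an arc through such a point with generic point in the component and $\hbar\neq0$. Pulling back $R_\hbar$ gives a free $k[[u]]$-algebra $\Lambda$.

The bracket $\hbar^{-1}[-,-]$ induces a nondegenerate Poisson bracket on $\Lambda/u=k[x_1,\dots,x_n]/(x_i^p)$. This algebra has no nonzero proper Poisson ideal, and its Poisson centre is $k$. Saturating and reducing modulo $u$, we see that $\Lambda[u^{-1}]$ is simple with centre $k((u))$. This is a contradiction.

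(b) The multiplication $\As_{\hbar,-\chi}\otimes\As_{\hbar,\chi}\to\As_{\hbar,0}$ is surjective at $\hbar=0$. By the contraction principle it is surjective everywhere. So $\bigoplus\As_\chi$ is strongly graded, which is the first claim. By \eqref{KV}, $\hbar$ acts surjectively on the higher cohomology of $\As_{\hbar,\chi}$. This cohomology is graded and bounded below, so it vanishes. Now put $\hbar=1$.

(c) By (N2), the open subset of $X_\theta$ where $\prod\alpha\neq0$ is affine. Apply (b) there.

(d) The scheme $\Yf$ is regular, irreducible, and finite of degree $p^r$ over $\Xf\times\AAA^1$. Over $\Xf\times\AAA^1$ the sheaf is maximal Cohen--Macaulay of rank $p^{r+\dim V}$. \qed

\paragraph{D. Splitting.}
A hat will denote base change from $k[Z]$ to its completion at the vertex.

\begin{lem}\label{brauer}
The group $H^2_{\text{\rm\'et}}(\wh\Xf,\Gm)$ has no $p$-torsion.
\end{lem}

\pf Put $\nu=\Gm/\Gm^p$. The scheme $\wh\Xf$ is regular with finite Frobenius. So we have Cartier's exact sequence of \'etale sheaves (see \cite[III.4]{Mi} and \cite{Sh})
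\[
0\to\nu\xrightarrow{\ d\log\ }Z^1\xrightarrow{\ 1-\Car\ }\Omega^1\to0.
\]
By flat base change and \eqref{ext}, the groups $H^0$ and $H^1$ of $Z^1$ and $\Omega^1$ on $\wh\Xf$ are the products of the graded pieces of the same groups on $\Xf$.

A homogeneous $1$-form $\beta_0$ has positive degree. Choose homogeneous closed forms $\beta_j$ with $\Car\beta_{j+1}=\beta_j$. Then $\sum_{j\geq1}\beta_j$ converges, and $\Car-1$ takes it to $\beta_0$. So $1-\Car$ is surjective on $H^0$.

It follows that $H^1(\nu)$ is the group of $\tau$-fixed vectors. The component of least positive degree of such a vector must vanish. So by Lemma \ref{H1} the vector lies in the $r$-dimensional space of degree $0$. Hence $H^1(\nu)$ has at most $p^r$ elements. By Lemma \ref{H1} again, $P/pP$ embeds into $H^1(\nu)$. Thus $\on{Pic}(\wh\Xf)\to H^1(\nu)$ is surjective. Its cokernel is the $p$-torsion in question. \qed

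\medskip
The equations $\wt\xi^{\,p}-\wt\xi=s(\xi)$ split after completion. This gives central idempotents $e_\lambda\in\wh\Ac_0$, $\lambda\in P/pP$, such that $\wt\xi$ specializes to $\xi(\lambda)$ on $e_\lambda$. By \eqref{moment}, $ae_\lambda=e_{\lambda+\chi}a$ for $a\in\Ac_\chi$.

The pullback of $\wh\As_0e_0$ to $\wh\Mc^\circ$ is the corner $e_0\wh\Ac e_0$ of an Azumaya algebra. So $\wh\As_0e_0$ is Azumaya on $\wh\Xf$, and its rank is $p^{\dim V}$. By Lemma \ref{brauer} it equals $\sEnd(F_0)$ for a vector bundle $F_0$.

Put $F_\lambda=\wh\As_\lambda\otimes_{\wh\As_0}F_0$ for $\lambda\in P$. We use the same letter for the reflexive extension to each $\wh X_\theta$. Then
\begin{equation}\label{F}
\sHom(F_\lambda,F_\mu)=\wh\As_{\mu-\lambda}\,e_\lambda,\qquad F_{\lambda+p\chi}=F_\lambda\otimes\Oc(\chi).
\end{equation}
These formulas hold on $\wh\Xf$ by Proposition \ref{sheaves}(b), and on $\wh X_\theta$ by reflexivity. So the $F_\lambda$ satisfy (T1), and
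\begin{equation}\label{van}
H^{>0}(\wh X_\theta,\sHom(F_\lambda,F_\mu))=0\quad\text{if }\mu-\lambda\in\ol\theta.
\end{equation}

\paragraph{E. Generation.}
For each $\theta$ fix an element $\chi_\theta\in P\cap\theta$.

\begin{lem}\label{gen}
There is $J$, independent of $k$, such that for every $\lambda$ the objects $F_{\lambda-j\chi_\theta}$, $1\leq j\leq J$, generate $\Perf(\wh X_\theta,\sEnd(F_0))$.
\end{lem}

\pf Write $\chi=\chi_\theta$, $R^+=\bigoplus_{j\geq0}R_{j\chi}$ and $m=\dim Z+1$. Over $S$, choose the first $m$ steps of a bigraded free resolution of the $R^+$-module $R_0$, starting with $R^+\to R_0$. The generators of the later terms have weights $j\chi$ with $1\leq j\leq J$, for some $J$. We may assume that the sequence stays exact over $k$.

By flatness over $k[\hbar]$ and graded Nakayama, it lifts to an exact sequence of right modules over $\bigoplus_{j\geq0}R_{\hbar,j\chi}$. Put $\hbar=1$, pass to sheaves on $\wh X_\theta$, and multiply by $e_\lambda$. The lift of $R_0$ gives the zero sheaf. By \eqref{F} we obtain an exact sequence of locally projective objects
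\[
G_m\to\cdots\to G_1\to F_\lambda\to0,
\]
where each $G_i$ is a sum of objects $F_{\lambda-j\chi}$, $1\leq j\leq J$.

Its extension class lies in $H^m$ of a coherent sheaf, so it vanishes. Hence $F_\lambda$ is a summand of the complex $G_\bullet$. By induction, our thick subcategory contains $F_{\lambda+j\chi}$ for all $j\geq0$. In particular it contains all $F_\lambda\otimes\Oc(j\chi)$, $j\geq0$. These generate, since $\Oc(\chi)$ is ample. \qed

\section{Construction of the tilting family}

\paragraph{A. The walls.}
We return to $\CC$ for a moment. Let $Q_\chi=\Ac_0/\Ac_{-\chi}\Ac_\chi$. Let $\Sigma_\chi\subset P_\CC$ be the zero set of the kernel of $\CC[P_\CC]\to Q_\chi$.

\begin{prop}\label{walls}
Every component of $\Sigma_\chi$ of codimension $\leq1$ is a hyperplane $\alpha=c$ with $\alpha\in\Delta$, $c\in\QQ$. The fibres of $Q_\chi$ are nonzero on a dense open subset of it.
\end{prop}

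\pf Let $\Gamma$ be such a component, and let the domain $D\supset S$ be a model of $\CC[\Gamma]$. The ideal of $\Gamma$ is a minimal prime over the kernel above. So $Q_\chi\otimes\CC(\Gamma)\neq0$.

The algebra $Q_{\chi,S}\otimes_{S[P_S]}D$ has a filtration whose associated graded algebra is commutative and finitely generated over $D$. After inverting an element of $D$, it is therefore a nonzero free $D$-module. This proves the second claim. With Proposition \ref{sheaves}(c) it also gives:
\begin{itemize}
\item[($*$)] At every closed point of $\Spec D$, some $\alpha\in\Delta$ takes a value in the prime field.
\end{itemize}

At most one $\alpha\in\Delta$ is constant on $\Gamma$. So at most one has image in $D$ algebraic over $\QQ$. Suppose that none has image in $\QQ$. Let $K$ be the algebraic closure of $\QQ$ in the fraction field of $D$. After localization, $\Spec D$ has geometrically integral fibres over almost all primes of $K$. The transcendental $\alpha$'s are nonconstant on almost all of these fibres.

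By Chebotarev's theorem we can choose such a fibre on which the algebraic $\alpha$, if there is one, does not lie in $\FF_p$. Then $\prod(\alpha^p-\alpha)$ is a nonzero function on this fibre. This contradicts ($*$). \qed

\medskip
Fix a basis $\epsilon_1,\dots,\epsilon_r$ of $P$. We take for $N$ a common denominator of the numbers $c$ occurring for $\chi=\pm\epsilon_i$.

\paragraph{B. Constancy on alcoves.}
Let $p\equiv-1\bmod N$ be large. Write $\lambda\sim\mu$ if each of $F_\lambda,F_\mu$ is a summand of a sum of copies of the other. A {\em cube} will be a closed cube in $P_\RR$ with edges parallel to the $\epsilon_i$.

\begin{lem}\label{cube}
Let $I$ be a cube inside an alcove. As $p\to\infty$, a proportion $1-O(1/p)$ of the points of $P\cap pI$ lie in a single equivalence class.
\end{lem}

\pf For $\chi=\pm\epsilon_i$, choose equations of $\Sigma_\chi$ that lie in $\Ac_{-\chi}\Ac_\chi$ already over $S$. Suppose one of them is nonzero at $\lambda\bmod p$. Then it is a unit of $\wh\Ac_0e_\lambda=\End(F_\lambda)$. By \eqref{F}, $F_\lambda$ is then a summand of a sum of copies of $F_{\lambda+\chi}$.

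For $c\in\frac1N\ZZ$, the integer $(p+1)c$ is congruent to $c$ modulo $p$. So $\alpha(\lambda)\equiv c$ implies $\alpha(\lambda/p)\in c+c/p+\ZZ$. For large $p$ this is impossible when $\lambda/p\in I$.

The other components of the $\Sigma_\chi$ have dimension $\leq r-2$ and bounded degree. They have $O(p^{r-2})$ points with coordinates in $\FF_p$. Also $P\cap pI$ embeds into $P/pP$. Hence $\lambda\sim\lambda+\epsilon_i$ fails for only $O(p^{r-2})$ edges of the box $P\cap pI$.

Join two independent uniformly random points of the box by changing one coordinate at a time. Each of the $r$ segments lies on a uniformly distributed coordinate line, and the number of such lines has order $p^{r-1}$. So the two points are equivalent with probability $1-O(1/p)$. \qed

\medskip
In each alcove we now choose finitely many cubes, compatibly with translation by $P$, subject to two conditions:
\begin{itemize}
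\item the union of their interiors is connected;
\item if $A-B$ meets $\theta$, then $I-I'\subset\theta$ for some chosen cubes $I\subset A$, $I'\subset B$.
\end{itemize}
To see that this is possible, cut $P_\RR\times P_\RR$ by the hyperplanes on which $\alpha(a)$, $\alpha(b)$ or $\alpha(a-b)$ lies in $\frac1N\ZZ$. There are finitely many regions modulo $P\times P$. Put a product of cubes in each of them, and then add cubes to achieve connectedness.

Fix a sufficiently large $p$. The classes given by Lemma \ref{cube} agree for overlapping cubes. So each alcove $A$ determines one class. Choose $\lambda_A\in pA$ in this class, with $\lambda_{A+\chi}=\lambda_A+p\chi$.

The sheaves $F_{\lambda_A}$ form a tilting family on the $\wh X_\theta$. Condition (T1) was noted after \eqref{F}. Condition (T3) follows from \eqref{van} and the choice of cubes. Finally, the class of $\lambda_A$ contains a progression $\lambda-j\chi_\theta$, $1\leq j\leq J$, since it contains almost all points of a box. So (T2) follows from Lemma \ref{gen}.

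\paragraph{C. Gradings.}
We take $k$ countable and not algebraic over $\FF_p$. The next lemma is a version for modules of a result of Vologodsky \cite[Appendix]{BF}.

\begin{lem}\label{grade}
Let $G$ be a finite $P$-graded $\wh R$-module with no nontrivial $P$-graded self-extensions. Then $G$ is the completion of a finite bigraded $R$-module.
\end{lem}

\pf Let $\men\subset R$ be the ideal of the vertex. The family $t^*G$, $t\in\Gm$, is compatibly trivial on all infinitesimal neighbourhoods of $t=1$. So the set of $t$ fixing the isomorphism class of $G/\men^nG$ is a dense constructible subgroup of $\Gm$, that is, all of $\Gm$.

Fix $t\in k^*$ of infinite order. The spaces of weight $0$ homomorphisms $t^*(G/\men^nG)\to G/\men^nG$ are finite-dimensional, so they satisfy the Mittag-Leffler condition. Each contains an isomorphism. Hence $t^*G\simeq G$.

This gives an invertible operator $g$ on $G$ with $g(fx)=t^{\deg f}f\,g(x)$. Its eigenvalues on $\men^nG/\men^{n+1}G$ have the form $ct^j$, where $j\geq n$ and $c$ lies in a fixed finite set. So each generalized eigenspace in $G/\men^nG$ stabilizes as $n$ grows. The sum of the limits is a finite $R$-module with completion $G$. Choosing representatives of the eigenvalues modulo $t^\ZZ$ gives the grading. \qed

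\medskip
By \eqref{F} and Propositions \ref{cox}(b) and \ref{sheaves}(a),
\[
H^i(\wh\Xf,\sHom(F_\lambda,F_\mu))=0,\qquad i=1,2,
\]
for all $\lambda,\mu$. An extension of reflexive modules that splits on $\wh\Mc^\circ$ is split. So Lemma \ref{grade} applies to the modules $\Gamma(\wh\Mc^\circ,F_{\lambda_A})$.

Let $F$ be the sum of the resulting $T\times\Gm$-equivariant bundles on $\Mc^\circ_k$, over representatives of the alcoves modulo $P$. Then $H^1(\sEnd F)=H^2(\sEnd F)=0$, and $\End(F)$ is maximal Cohen--Macaulay. Both facts can be checked after completion.

\paragraph{D. Lifting and proof of Theorem \ref{family}.}
Let $\WW$ be the ring of Witt vectors of $k$. Lifting \'etale coordinates on $S$ to algebraically independent elements, we lift $S\to k$ to an embedding $S\to\WW$. Since $\WW$ has the cardinality of the continuum, the inclusion $S\subset\CC$ extends to an embedding $\WW\subset\CC$.

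\begin{lem}
There is a finite reflexive bigraded $R_\WW$-module $G$, with a decomposition lifting that of $F$, such that $G$ restricts to $F$ on $\Mc^\circ_k$ and $\End(G)/p=\End(F)$.
\end{lem}

\pf As $H^2(\sEnd F)=0$, we can lift $F$, summand by summand, to compatible equivariant bundles $F^{(n)}$ over $\WW/p^n$. Let $G=\varprojlim H^0(F^{(n)})$, the limit being taken degree by degree. The graded pieces of the terms have finite length. So $G$ has no $p$-torsion and $G/p=\bigcap K_n$, where $K_n\subset H^0(F)$ is the image of $H^0(F^{(n)})$. In particular $G$ is finitely generated.

Let $L_n$ be the kernel of $p^{n-1}:H^1(F)\to H^1(F^{(n)})$. The connecting maps give $K_n/K_{n+1}\simeq L_{n+1}/L_n$. The module $H^1(F)$ is noetherian by \eqref{ext}, and is supported outside $\Mc^\circ_k$. So the $K_n$ stabilize, and $G/p$ restricts to $F$. Consequently $G/p^n$ restricts to $F^{(n)}$.

It follows that $\End(G)=\varprojlim\End(F^{(n)})$, degree by degree. This reduces to $\End(F)$ because $H^1(\sEnd F)=0$. Finally, the double dual of $G$ also restricts to the $F^{(n)}$. So it retracts onto $G$, and $G$ is reflexive. \qed

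\medskip
The summands of $G$ and their twists define equivariant reflexive sheaves $M_A$ on $Z_\WW$ and $E_A$ on $X_{\theta,\WW}$. The sheaves $\sHom(E_B,E_A)$ are flat over $\WW$. They restrict to $\sHom(F_{\lambda_B},F_{\lambda_A})$ on $\wh X_\theta$, compatibly with composition. We check the three conditions.

(T1) The module $\End(G)$ is maximal Cohen--Macaulay because its reduction is. The cokernel of
\[
\sHom(E_B,E_A)\otimes\sHom(E_A,E_B)\longrightarrow\sEnd(E_A)
\]
vanishes on $\wh X_\theta$. By the contraction principle it vanishes everywhere.

(T3) The graded pieces of the higher cohomology are finite $\WW$-modules on which $p$ acts surjectively. So they are zero.

(T2) In the derived category of $\Bs_\theta$-modules, consider the cone of the evaluation map
\[
R\Hom(E_A,E_A(\chi))\otimes^L_{\End(E_A)}E_A\longrightarrow E_A(\chi).
\]
It is equivariant and bounded above, with coherent cohomology. Its derived restriction to $\wh X_\theta$ is the analogous cone there, which is zero. The contraction principle, applied to the top cohomology sheaf, shows that the cone is zero. So $E_A$ generates all its twists, and hence the whole category.

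Base change along $\WW\subset\CC$ now proves Theorem \ref{family}, and with it Theorem \ref{main}. \qed

\section{The Grothendieck resolution and the $\sel_3$-flober}

We prove Theorem \ref{groth}. Now all the $X_\theta$ are smooth, and we view $\rho_\theta$ as taking values in $D^b(X_\theta)$, with $\rho_\theta(M_A)=E^\theta_A$.

\paragraph{A. The walls are integral.}
Let $G$ be the simply connected group of $\gen$ and $U$ a maximal unipotent subgroup. Then $\Delta$ consists of the positive coroots, and $\Pc_\theta\simeq T^*(G/U)$ for the dominant $\theta$. We use the standard symplectic form, which has the properties in Proposition \ref{cox}(a).

By \cite{GR}, the algebra $D(G/U)$ of global differential operators has associated graded algebra $\CC[T^*(G/U)]$. So $R_\hbar$ is its Rees algebra. The map $\sigma$ is transposition with respect to the invariant volume form, so $\wt\xi$ is the Lie derivative on half-densities. Thus the fibre of $\Ac_0$ at $\lambda$ is the quotient $U_\lambda$ of the enveloping algebra with infinitesimal character $\pm\lambda$.

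The image of $\Ac_{-\chi}\Ac_\chi$ in $U_\lambda$ is nonzero. Indeed, the symbols $R_{-\chi}R_\chi$ do not all vanish at a regular nilpotent element, which is a smooth point of $Z$.

If no coroot is integral on $\lambda$, then all Verma modules over $U_\lambda$ are simple and faithful. By Duflo's theorem \cite{Du} that every primitive ideal is the annihilator of a simple highest weight module, $U_\lambda$ is simple. So $Q_\chi$ has zero fibre at $\lambda$. This applies to a very general point of any hyperplane $\alpha=c\notin\ZZ$. By Proposition \ref{walls}, we can take $N=1$.

\paragraph{B. Slopes.}

\begin{lem}\label{slope}
One can choose $F_0$ so that, for every $\theta$ and every curve $\ell$ in the zero section of $X_\theta$, the bundle $F_\lambda|_\ell$ has slope $\langle\lambda/p,\ell\rangle$.
\end{lem}

\pf Restrict the bundle of Proposition \ref{sheaves}(d) to $\ell\times\{(\hbar\lambda,\hbar)\}\subset\Yf$. At $\hbar=1$ we get $\sHom(F_\lambda,F_{\lambda+\chi})|_\ell$. At $\hbar=0$ we get a bundle independent of $\lambda$. So the slope of $F_\lambda|_\ell$ is an affine function of $\lambda$. By \eqref{F} its linear part is as stated.

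Compose $\sigma$ with the dilation by $t$, where $t^q=-1$. The resulting anti-automorphism fixes $\hbar$ and $e_0$. So $t^*F_0\simeq F_0^\vee\otimes L$ for a line bundle $L$. Dilations fix the zero sections pointwise. Hence $(\det F_0)^2$ and $L^{\on{rk}F_0}$ have equal degrees on all our curves. Since $\on{rk}F_0$ is odd, a twist of $F_0$ by suitable powers of $L$ and $\det F_0$ has degree $0$ on all of them. \qed

\paragraph{C. Flop functors.}
Let $\theta,\theta'$ be adjacent chambers with wall $D$. By \cite[\S6C]{BKS}, the diagram $X_\theta\to Z_D\leftarrow X_{\theta'}$ is locally the product of the Atiyah flop with a smooth variety. Let $\Phi_{\theta\theta'}$ be the flop functor, given by pullback and pushforward through the fibre product. Let $\alpha$ be the coroot vanishing on $D$ and positive on $\theta$. It is the class of the contracted curves $\ell\subset X_\theta$.

\begin{lem}\label{flop}
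If $-1<\alpha<0$ on $A$, then $\Phi_{\theta\theta'}\rho_\theta\simeq\rho_{\theta'}$ on $\Ec_A$.
\end{lem}

\pf Put $E=E_A^\theta$. Apply (T3) to the alcoves $A+\chi$ and $A$, with $\chi\in D$ large. This shows that $\sEnd(E)$ has no higher direct images on $Z_D$. The fibres have dimension $\leq1$, so $H^1(\ell,\sEnd(E)|_\ell)=0$. Thus the degrees of the summands of $E|_\ell$ differ by at most $1$. By Lemma \ref{slope} their mean lies in $(-1,0)$. So they are $-1$ and $0$.

The conormal bundle of $\ell$ is a sum of copies of $\Oc(1)$ and $\Oc$. Hence $E$ is a sum of copies of $\Oc$ and $\Oc(-1)$ on the formal neighbourhood of $\ell$. The Atiyah flop functor takes both of these to line bundles. So $\Phi_{\theta\theta'}(E)$ is a vector bundle, and it must be the strict transform $E_A^{\theta'}$. On complexes of sums of summands of $E$, the functor can therefore be computed termwise. \qed

\medskip
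To a cell $C$ of $\Hc$ attach the cell $C^-$ of $\Hc_1$ that agrees with $-C$ near $0$. The categories $\Ec_{C^-}$ form an $\Hc$-schober. Identify $\Ec_{\theta^-}$ with $D^b(X_\theta)$ by $\rho_\theta$. For any two chambers, the set $\theta^--(\theta')^-$ meets $\theta'$. So under our identifications the flopping functor from $\theta$ to $\theta'$ is $\rho_{\theta'}\circ(\rho_\theta|_{\Ec_{\theta^-}})^{-1}$. For adjacent chambers this is $\Phi_{\theta\theta'}$, by Lemma \ref{flop}. Theorem \ref{groth}(a) is proved.

\paragraph{D. Comparison with the flober.}
Let $\gen=\sel_3$, and let $l_C:Y_0\to Y_C$ be the projections of the flop diagram \cite[\S7B]{BKS}. For a chamber we have $Y_\theta=X_\theta$. We use the theorem of \cite[\S8]{BKS} that the flober satisfies idempotency and collinear transitivity.

By that theorem, $Rl_{\theta'*}Ll_\theta^*$ is the composite of the flop functors along a minimal gallery from $\theta$ to $\theta'$. Lemma \ref{flop} applies to $A=\theta^-$ at every step. Putting $A'=(\theta')^-$ and using (T3), we get
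\[
R\Hom_{Y_0}(l_{\theta'}^*E_{A'}^{\theta'},\,l_\theta^*E_A^\theta)=R\Hom_{X_{\theta'}}(E_{A'}^{\theta'},E_A^{\theta'})=\Hom_Z(M_{A'},M_A).
\]
These identifications respect composition, as one checks at the generic point. So $M_{\theta^-}\mapsto l_\theta^*E^\theta_{\theta^-}$ embeds the category at the origin into $D^b(Y_0)$. It takes $\Ec_{C^-}$ onto the thick subcategory of $D^b(Y_C)$ generated by the $D^b(X_\theta)$ with $\theta\geq C$.

Collinear transitivity of the flober for the triples $(\theta,C\circ\theta,C)$ shows that its pushforward functors preserve these subcategories. By adjunction they restrict to our functors $\gamma$. So our germ is the asserted subdiagram, and axiom (3) makes the Schubert transform invertible on it.

\paragraph{E. The full Schubert transform.}
We use the argument with Serre functors by which Kawamata \cite{Kaw} relates derived equivalence to $K$-equivalence. In the notation of \cite[\S7C]{BKS}, we may assume by symmetry that the points of $Y_C$ and $Y_{-C}$ have the form
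\[
(p_1,p_2,l_{12},x)\quad\text{and}\quad(p_3,l_{13},l_{23},x),\qquad x\in\gen.
\]
Take $y=(p_1,p_2,l_{12},0)$ with $p_1\neq p_2$, and let $K$ be the transform of $\Oc_y$. Its support is the proper set $l_{-C}(l_C^{-1}(y))$.

The variety of complete triangles maps onto the incidence variety of triangles \cite[\S7A]{BKS}. So the support of $K$ contains the curve on which $x=0$, $p_3=p_2$, $l_{13}=l_{12}$, and $l_{23}$ is any line through $p_2$. This curve is an exceptional fibre of the map forgetting $l_{23}$, which is the blowup of a smooth centre of codimension $2$. So the canonical bundle $\omega_{Y_{-C}}$ has degree $-1$ on it.

An equivalence commutes with the Serre functor on objects with proper support. If the transform were an equivalence, we would thus have $K\otimes\omega_{Y_{-C}}\simeq K$. Take a component of the support containing our curve, and a cohomology sheaf of $K$ that is nonzero at its generic point. Pull this sheaf back to a resolution of the component and take determinants modulo torsion. We find that $\omega_{Y_{-C}}$ is torsion there, which contradicts the degree $-1$. This completes the proof of Theorem \ref{groth}. \qed

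\end{document}
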